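\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Tr{\mathrm{Tr}}
\def\op{\mathrm{op}}
\def\ev{\mathrm{ev}}
\def\A{{\cal A}}
\def\E{{\cal E}}
\def\F{{\cal F}}
\def\K{{\cal K}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\U{{\cal U}}
\def\g{{\mathbf g}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\title{Negativity and Mutual Information\\ of Two Intervals in CFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the logarithmic negativity of two disjoint intervals in the vacuum of the massless Dirac field, for the ordinary partial transposition, and of the free boson at the self-dual radius. It is given by a quotient of two Jacobi theta constants. We also determine the mutual information of two intervals for the boson at the radius of the XX chain, and for the chiral net $SU(2)_1$. The proofs fold the two intervals onto one and pass to new Fermi fields, for which the functionals involved become quasi-free. No continuation in the number of replicas is used.
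\end{abstract}

\section{Introduction}

Let $A=(a_1,b_1)$ and $B=(a_2,b_2)$, $b_1<a_2$, be two intervals with cross ratio
$$x=\frac{(b_1-a_1)(b_2-a_2)}{(a_2-a_1)(b_2-b_1)}\in(0,1).$$
Their vacuum correlations are measured by the mutual information $I(A,B)$. Their entanglement is measured by the logarithmic negativity $\E(A,B)=\ln\|\rho^{T_A}\|_1$ of \cite{VW}. For the compactified free boson, Calabrese, Cardy and Tonni expressed $\Tr\rho^n$ and $\Tr(\rho^{T_A})^n$ through Riemann theta functions of genus $n-1$ \cite{CCT1,CCT3}; see \cite{FPS} for $n=2$. To obtain $I$ and $\E$ one has to continue these expressions to $n=1$, and they left this as an open problem.

The negativity has been out of reach even for the Dirac field, because the partial transpose of a quasi-free fermionic state is a combination of two non-commuting Gaussian operators \cite{EZ}. Its integer moments are known and agree with those of the self-dual boson \cite{CTC}, and there are upper and lower bounds \cite{HW}. For the compactified boson there are expansions of $I$ at small $x$ \cite{CCT2} and numerical extrapolations \cite{DCT}. The exact results known to us concern Gaussian operators: the mutual information of free fermions \cite{CH,LX}, both quantities for the chiral current \cite{ACHP,AHRT}, and the fermionic negativity of \cite{SSR}, a different quantity which keeps only one of the two Gaussian operators. In addition, the R\'enyi entropies of the self-dual boson coincide with those of the Dirac field \cite{HLR}. For recent work on the relation with the global index, see \cite{BDT,Xu}.

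Longo and Xu \cite{LX} computed the mutual information of free fermions without replicas. They approximate the local algebras by matrix algebras, control the limit by monotonicity, and evaluate the resulting one-particle trace by the spectral theory of the Hilbert transform on intervals. Here we bring the non-Gaussian problems above within the reach of this method. We prove the following.

1) Theorem \ref{main1}: for the massless Dirac field, and for the boson at the self-dual radius (the $SU(2)_1$ WZW model),
$$\E(A,B)=\sum_{j=0}^\infty\ln\coth\frac{(2j+1)\pi^2}{4\ell}
=\frac12\ln\frac{\theta_3(e^{-2\ell})}{\theta_2(e^{-2\ell})},\qquad
\ell=\ln\frac{1+\sqrt x}{1-\sqrt x},$$
where the argument of the theta constants is the nome. In particular $\E\sim2e^{-\pi^2/(4\sqrt x)}$ as $x\to0$. Decay of this type, which no expansion in powers of $x$ can detect, was seen numerically in other critical models \cite{MRPR,WMB}.

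2) Theorem \ref{main2}: write $x=\sin^2(\alpha/2)$, $0<\alpha<\pi$, and
\begin{equation}\label{g}
g(\alpha)=\frac\pi2\int_0^\infty\frac{\ln\cosh\alpha s}{\sinh^2\pi s}\,ds .
\end{equation}
For the boson at the radius of the XX chain,
$$I(A,B)=-\tfrac13\ln(1-x)+\tfrac12\ln2-g(\alpha)-g(\pi-\alpha),$$
and for the chiral net $SU(2)_1$ we have $I(A,B)=-\frac16\ln(1-x)-g(\alpha)$.

The new step is a change of Fermi fields. We identify $A$ with $B$ by an involution and form the sum and the difference of the two copies of the Bose field. In the models above the difference has integral charges, so it can be fermionized. For the new fermions the functional is quasi-free, with Ramond covariance in some components. After partial transposition this covariance has eigenvalues outside $[0,1]$, and these give the negativity.

Several ingredients are borrowed. The description of symmetric intervals by copies of the theory on one interval is used in \cite{LMR,RT}, and the twisted vertex operator comes from \cite{DJKM,Jing}. The entropy of one interval for Ramond fermions, in which integrals of the form \eqref{g} appear, was studied in \cite{HN,KVW}.

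The fermionization works only at special radii, and the problem for a general radius remains open. All our statements concern the continuum theories; we do not prove convergence of the corresponding spin chain quantities.

Section \ref{prelim} defines the quantities and the models. The negativity is computed in \S\ref{neg} and the mutual information in \S\ref{mut}, where we also compare with the known limits.

\section{Preliminaries}\label{prelim}

\subsection{Relative entropy and negativity}

We denote by $S(\varphi,\omega)$ Araki's relative entropy, which for density matrices is $\Tr\,\rho_\varphi(\ln\rho_\varphi-\ln\rho_\omega)$. We need three facts from \cite[Ch.~5]{OP}.

\begin{theorem}\label{OP}
For normal states on a von Neumann algebra $\M$:

(1) $S(\varphi,\omega)$ is the limit of the relative entropies of the restrictions to any increasing sequence of subalgebras which generates $\M$;

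(2) $S$ is additive under tensor products;

(3) if both states are invariant under an action of a compact group, $S$ is unchanged by restriction to the fixed point algebra.
\end{theorem}

For a local net $\A$ with vacuum $\omega$, the mutual information $I(A,B)$ is the relative entropy of $a\otimes b\mapsto\omega(ab)$ with respect to $\omega\otimes\omega$ on $\A(A)\bar\otimes\A(B)$. Normality of the first state will come out of the proofs.

\begin{definition}\label{defneg}
Let $\M,\N$ be graded von Neumann algebras which commute in the graded sense (the grading may be trivial), and let $\omega$ be an even normal state. For homogeneous $a\in\M$, $b\in\N$ of degrees $\partial a,\partial b\in\{0,1\}$ put
$$\omega^T(a^{\op}\otimes b)=i^{\,\partial a\,\partial b}\,\omega(ab).$$
The logarithmic negativity is $\ln\|\omega^T\|$, where $\M^{\op}\otimes\N$ carries the spatial norm. For $\M=\A(A)$, $\N=\A(B)$ it is denoted by $\E(A,B)$.
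\end{definition}

For matrix algebras this is the usual $\ln\|\rho^{T_A}\|_1$, since transposition identifies $\M^{\op}$ with $\M$. In the graded case let $P\in\M$ be the parity operator. The Jordan--Wigner identification used in \cite{EZ,CTC} sends $ab$ to $aP\otimes b$ for odd $a,b$. Since $iaP=e^{-i\pi P/4}ae^{i\pi P/4}$, it differs from ours by a local unitary, which does not change the norm.

If $\omega^T$ has a normal extension, Kaplansky's density theorem shows that $\E(A,B)$ is the limit of the usual negativities along any increasing generating sequences of graded matrix subalgebras.

\subsection{Lattice nets}\label{lattice}

For real test functions on the line let
$$\sigma(\rho,\rho')=\frac\pi2\iint{\rm sgn}(t-t')\,\rho(t)\rho'(t')\,dt\,dt'.$$
Let $\Lambda\subset\R^2$ be a lattice. To each $\rho=(\rho_L,\rho_R)\in C_c^\infty(\R,\R^2)$ with charge $q=\int\rho\in\Lambda$ one associates a unitary $W(\rho)$. The relations are $W(\rho)W(\rho')=e^{i\Sigma(\rho,\rho')}W(\rho+\rho')$, where
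\begin{equation}\label{Sigma}
\Sigma(\rho,\rho')=\sigma(\rho_L,\rho_L')-\sigma(\rho_R,\rho_R')+\frac\pi2(q_Lq_R'-q_Rq_L').
\end{equation}
The vacuum state is
\begin{equation}\label{vac}
\omega(W(\rho))=\delta_{q,0}\exp\Big(\frac12\iint\ln|t-t'|\;\rho(t)\cdot\rho(t')\,dt\,dt'\Big),
\end{equation}
with the Euclidean product on $\R^2$. In the vacuum representation, $\A(A)$ is generated by the $W(\rho)$ with support in $A$, and $\omega$ is faithful on it. This is the standard Weyl form of the following models.

\begin{itemize}
\item The {\it massless Dirac field}: $\Lambda=\Z^2$, $q=(m,n)$, graded by the parity of $m+n$. Here $W(\rho)$ is $i^{-mn}$ times the product of the unitaries of Theorem \ref{bf} below for the two chiralities.
\item The {\it compactified boson} with parameter $\eta$ as in \cite{CCT1}: $\Lambda_\eta$ consists of the vectors
$$q=m\sqrt{\eta/2}\,(1,1)+\frac{n}{\sqrt{2\eta}}\,(1,-1),\qquad m,n\in\Z.$$
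This net is local. The self-dual radius is $\eta=1$. The radius of the XX chain is $\eta=2$, or equivalently $\eta=\frac12$.
\item The {\it chiral net} $SU(2)_1$: the subnet of the self-dual boson given by $\rho_R=0$, so that $m=n$.
\end{itemize}

We transport test functions as measures $\rho\,dt$. Then \eqref{Sigma} and \eqref{vac} are invariant under M\"obius maps with no pole in the convex hull of the supports. Hence $I$ and $\E$ depend only on $x$.

If $\rho^A,\rho^B$ are supported in $A,B$ and have charges $-q,q$, then \eqref{Sigma} gives
\begin{equation}\label{phase}
W(\rho^A)W(\rho^B)=i^{\,q_L^2-q_R^2}\,W(\rho^A+\rho^B).
\end{equation}
For $\Lambda_\eta$ the phase is $(-1)^{mn}$.

\subsection{The chiral fermion on an interval}

Let $J=(0,L)$. Let $\F$ be the factor generated in the vacuum representation by a complex chiral fermion $\psi=(\psi_1+i\psi_2)/\sqrt2$ smeared in $J$. The fields $\psi_j$ are real, with $\{\psi_j(u),\psi_k(v)\}=\delta_{jk}\delta(u-v)$. We write $\F^{\ev}$ for the even part and $\U$ for the gauge invariant part. Define operators on $L^2(J)$ by the kernels
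$$C_\kappa(u,v)=\frac{\kappa}{4\pi i\,\sin\frac\kappa2(u-v-i0)},\qquad
R_\kappa(u,v)=\frac{\kappa}{2\pi i}\cot\kappa(u-v-i0),\qquad \Pi(u,v)=\frac1{2\pi}.$$
Thus $C_0$, with kernel $1/(2\pi i(u-v-i0))$, is the vacuum two-point function of $\psi_j$. We use the boson--fermion correspondence in the following form \cite{PS,CR}.

\begin{theorem}\label{bf}
(1) For $\rho\in C_c^\infty(J,\R)$ with $\nu=\int\rho\in\Z$ there are unitaries $w(\rho)\in\F$ of gauge charge $\nu$. They generate $\F$ and satisfy
\begin{gather*}
w(\rho)w(\rho')=e^{i\sigma(\rho,\rho')}w(\rho+\rho'),\\
w(\rho)\psi(u)w(\rho)^*=e^{i\pi\int{\rm sgn}(v-u)\rho(v)dv}\,\psi(u).
\end{gather*}
(2) For $\kappa\in i\R$ or $0<\kappa<2\pi/L$, the quasi-free state $\omega_\kappa$ in which $\psi_1,\psi_2$ are uncorrelated and have two-point function $C_\kappa$ is normal and faithful on $\F$, and
$$\omega_\kappa(w(\rho))=\delta_{\nu,0}\exp\Big(\frac12\iint\ln\Big|\frac2\kappa\sin\frac{\kappa(u-v)}2\Big|\,\rho(u)\rho(v)\,du\,dv\Big).$$
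\end{theorem}

The state $\omega_\kappa$ is the vacuum for the coordinate $t(u)=\tan\frac\kappa2(u-\frac L2)$ if $\kappa>0$, and for $t(u)=e^{|\kappa|u}$ if $\kappa\ne0$ is imaginary. In the variable $y=\ln\frac{t(u)-t(0)}{t(L)-t(u)}\in\R$, the operator $C_\kappa$ acting on half-densities is convolution by $1/(4\pi i\sinh\frac12(y-i0))$. By Fourier transformation,
\begin{equation}\label{diag}
C_\kappa=(1+e^{2\pi p})^{-1},\qquad p=-i\,d/dy .
\end{equation}

Let ${\bf c}$ be the charge conjugation $\psi_2\mapsto-\psi_2$. The unitaries ${\bf c}(w(\rho))$ and $w(-\rho)$ implement the same automorphism of $\F$, so they differ by a character of $\rho$. This character is trivial for $\nu=0$, because $\omega_0\circ{\bf c}=\omega_0$. After multiplying $w(\rho)$ by $z^\nu$ for a suitable phase $z$, we may therefore assume
\begin{equation}\label{cc}
{\bf c}(w(\rho))=w(-\rho).
\end{equation}

\section{Negativity in the case of free fermions}\label{neg}

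\subsection{Quasi-free functionals which are not positive}\label{qf}

Let $H$ be the complexification of an infinite dimensional separable real Hilbert space, with bilinear form $(h,k)=\langle\bar h,k\rangle$. The self-dual CAR algebra \cite{Ar} has generators $\chi(h)$, linear in $h$, with $\chi(h)^*=\chi(\bar h)$ and $\{\chi(h),\chi(k)\}=(h,k)$. We denote its grading by $\g$.

A {\it covariance} is a bounded operator $C$ with $C+C^t=1$. It defines a functional $\phi_C$ on polynomials in the generators. This functional vanishes on odd monomials and is given on even ones by Wick's rule, with contractions $\phi_C(\chi(h)\chi(k))=(h,Ck)$. It is a state when $0\le C\le1$.

Fix a covariance $Q$ with $0\le Q\le1$ and $\ker Q=0$, and let $\M$ be the von Neumann algebra in the GNS representation of $\phi_Q$.

\begin{lemma}\label{normal}
If $D=C-Q$ is trace class, then $\phi_C$ extends to a normal functional on $\M$. The extension depends holomorphically on $D$ in trace norm.
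\end{lemma}

\begin{proof}
The map $\partial_a(X)=\chi(a)X-\g(X)\chi(a)$ is a $\sigma$-weakly continuous graded derivation of $\M$, with $\|\partial_a\|\le2\|a\|$ and $\partial_a\chi(h)=(a,h)$. Since $D^t=-D$, the singular value decomposition gives
$$(h,Dk)=\sum_j\big((a_j,h)(b_j,k)-(b_j,h)(a_j,k)\big),\qquad\sum_j\|a_j\|\,\|b_j\|=\tfrac12\|D\|_1 .$$
Thus $T_D=\sum_j\partial_{b_j}\partial_{a_j}$ is $\sigma$-weakly continuous, with norm at most $2\|D\|_1$. On a monomial it is the signed sum of all single contractions with $D$. So $T_D$ is linear in $D$, and $e^{T_D}$ is the signed sum over all sets of disjoint contractions. Expanding Wick's rule for $C=Q+D$ gives $\phi_C=\phi_Q\circ e^{T_D}$.
\end{proof}

\begin{lemma}\label{norm}
If $C-Q$ is trace class and $C=C^*$, then
$$\ln\|\phi_C\|=\sum_{\lambda>1}\ln(2\lambda-1),$$
where the sum runs over the eigenvalues of $C$ larger than $1$, with multiplicity.
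\end{lemma}

\begin{proof}
Let $p_n\uparrow1$ be real projections of even finite rank. The matrix $p_nCp_n-\frac12p_n$ is $i$ times a real antisymmetric matrix, so a real change of basis splits it into $2\times2$ blocks. On the matrix algebra generated by $\chi(p_nH)$, the functional therefore has density $\bigotimes_j{\rm diag}(\lambda_j,1-\lambda_j)$. Here $\lambda_j\ge\frac12$ and $1-\lambda_j$ are the eigenvalues of $p_nCp_n$. The trace norm of this density is $\prod_{\lambda_j>1}(2\lambda_j-1)$.

By Lemma \ref{normal} and Kaplansky's theorem, these norms increase to $\|\phi_C\|$. The essential spectrum of $C$ lies in $[0,1]$. By the min-max principle, the eigenvalues of $p_nCp_n$ above $1$, listed in decreasing order, increase to those of $C$. Monotone convergence completes the proof.
\end{proof}

\subsection{A twisted representation and its continuation}

Adjoin to $\F$ a selfadjoint unitary $\gamma$ which anticommutes with $\psi_1,\psi_2$. More precisely, let $\hat\F$ be the algebra $\M$ of \S\ref{qf} for the generators $\gamma/\sqrt2,\psi_1,\psi_2$ and $Q=\frac12\oplus C_0\oplus C_0$. The map $\psi_j\mapsto i\gamma\psi_j$ preserves the relations and the vacuum, so it identifies $\F$ with the even part of $\hat\F$.

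Let $\kappa$ belong to the domain
$${\cal O}=\{\kappa\in{\mathbb C}\setminus(-\infty,0]:\ |{\rm Re}\,\kappa|<\pi/L\}.$$
Consider the quasi-free functional on $\hat\F$ with
\begin{equation}\label{two}
\langle\psi_1(u)\psi_1(v)\rangle=R_\kappa(u,v),\qquad
\langle\psi_2(u)\psi_2(v)\rangle=C_{2\kappa}(u,v),\qquad
\langle i\gamma\psi_1(u)\rangle=\sqrt{\frac{\kappa}{2\pi}},
\end{equation}
in which $\psi_2$ is uncorrelated with $\gamma$ and $\psi_1$. Its covariance differs from $Q$ by kernels which are smooth up to the boundary and holomorphic in $\kappa$. Such kernels define trace class operators. By Lemma \ref{normal}, restriction to the even part gives a holomorphic family $\varphi_\kappa$ of normal functionals on $\F$. Note that $\varphi_\kappa$ does not vanish on the odd part of $\F$.

\begin{proposition}\label{twist}
After replacing $w(\rho)$ by $(-1)^\nu w(\rho)$ if necessary, we have for all $\kappa\in{\cal O}$ and all $\rho$ of integral charge
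\begin{equation}\label{tan}
\varphi_\kappa(w(\rho))=\exp\Big(\frac12\iint\ln\tan\frac{\kappa|u-v|}2\;\rho(u)\rho(v)\,du\,dv\Big),
\end{equation}
where the logarithm is continued from $\kappa>0$. In particular
\begin{equation}\label{tanh}
\varphi_{\pm i}(w(\rho))=e^{\pm i\pi\nu^2/4}\exp\Big(\frac12\iint\ln\tanh\frac{|u-v|}2\;\rho(u)\rho(v)\,du\,dv\Big).
\end{equation}
\end{proposition}

\begin{proof}
Both sides of \eqref{tan} are holomorphic on $\cal O$, so we may assume $0<\kappa<\pi/L$. On the Fock space $\K$ of Bose oscillators $a_1,a_3,a_5,\dots$, with vacuum $\Omega$, put
$$\Phi(\theta)=\sum_{n>0\ {\rm odd}}\sqrt{2/n}\,(a_ne^{-in\theta}+a_n^*e^{in\theta}),\qquad
X(\theta)={:}e^{i\Phi(\theta)}{:}=\sum_{n\in\Z}X_ne^{-in\theta}.$$
Then $X(\theta)^*=X(\theta+\pi)$, $X_0\Omega=\Omega$ and $X_n\Omega=0$ for $n>0$. By the twisted boson--fermion correspondence \cite{DJKM,Jing}, the $X_n$ satisfy
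$$\{X_m,X_n\}=2(-1)^m\delta_{m+n,0}$$
and act irreducibly on $\K$. In particular $X$ can be smeared with any $L^2$ function. Since $\kappa L<\pi$, the formula
$$\pi_\kappa(\psi(u))=\sqrt{\frac{\kappa}{4\pi}}\,X(\kappa u),\qquad u\in J,$$
defines a representation of the CAR algebra of $J$.

We first show that the vector state of $\Omega$ is $\varphi_\kappa$. On ${\mathbb C}^2\otimes\K$ represent $\psi$ by $\sigma_x\otimes\pi_\kappa(\psi)$ and $\gamma$ by $\sigma_y\otimes1$, using the Pauli matrices. Then $i\gamma\psi$ is represented by $\sigma_z\otimes\pi_\kappa(\psi)$. The vector $(1,0)\otimes\Omega$ is annihilated by $\sigma_x\otimes X_n$ for $n>0$, and by $\sigma_x\otimes X_0+i\sigma_y\otimes1$. It is therefore a Fock vacuum and obeys Wick's rule. Its two-point functions are \eqref{two}, because
$$\langle\Omega,X(\theta)\Omega\rangle=1,\qquad
\langle\Omega,X(\theta)X(\theta')\Omega\rangle=i\tan\tfrac12(\theta-\theta'-i0),$$
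and $\cot\frac z2-\tan\frac z2=2\cot z$, $\cot\frac z2+\tan\frac z2=2/\sin z$.

Next we show that $\pi_\kappa$ is normal. The largest subrepresentation which extends normally to $\F$ contains $\Omega$. The operators $X$ smeared outside the arcs $\kappa J$ and $\kappa J+\pi$ intertwine $\pi_\kappa$ with $\pi_\kappa\circ\g$, so they preserve this subspace. It is thus invariant under all $X_n$, and equals $\K$.

Now let $V(\rho)=\exp\big(i\int\Phi(\kappa v)\rho(v)dv\big)$. Its vacuum expectation is the right side of \eqref{tan}. From $[\Phi(\theta'),\Phi(\theta)]=-i\pi\,{\rm sgn}\sin(\theta'-\theta)$ we see that the $V(\rho)$ obey the same Weyl relations as the $w(\rho)$, and that
$$V(\rho)X(\theta)V(\rho)^*=e^{i\pi\int{\rm sgn}\sin(\kappa v-\theta)\rho(v)dv}X(\theta).$$
On the two arcs this is the action of $\pi_\kappa(w(\rho))$, by Theorem \ref{bf}. Off the arcs it is multiplication by $(-1)^\nu$, and so is the action of $\pi_\kappa(w(\rho))$, which has parity $(-1)^\nu$. By irreducibility $\pi_\kappa(w(\rho))=\epsilon(\rho)V(\rho)$ for a character $\epsilon$.

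By \eqref{two}, $\varphi_\kappa\circ{\bf c}=\varphi_\kappa$. With \eqref{cc} this gives $\epsilon(\rho)=\epsilon(-\rho)$, so $\epsilon^2=1$. For $\nu=0$ it follows that $\epsilon(\rho)=\epsilon(\rho/2)^2=1$. Hence $\epsilon(\rho)=(\pm1)^\nu$, and by continuity the sign does not depend on $\kappa$. This proves \eqref{tan}.

For \eqref{tanh}, use $\ln\tan(\pm ir)=\pm\frac{i\pi}2+\ln\tanh r$ for $r>0$.
\end{proof}

\subsection{Folding the two intervals}

By M\"obius invariance we may take $B=(1,e^\ell)$ and $A=-B$, so that $x=\tanh^2(\ell/2)$. We set $L=\ell$ and identify $J$ with $A$ and $B$ by $t=-e^u$ and $t=e^u$.

\begin{proposition}\label{fold}
For the Dirac field and the self-dual boson, $\omega^T$ extends to a normal functional on $\M=\A(A)^{\op}\bar\otimes\A(B)$. Its norm is that of $\varphi_i\otimes\varphi_{-i}$ restricted to the fixed point algebra $(\F\bar\otimes\F)^{\ev}$ of $\g\otimes\g$. For the chiral net $SU(2)_1$ the same holds with $\varphi_i$ restricted to $\F^{\ev}$.
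\end{proposition}

\begin{proof}
The algebra $\M$ is generated by the unitaries $U=W(\rho^A)^{\op}\otimes W(\rho^B)$, where we regard $\rho^A,\rho^B$ as functions on $J$. The compact dual group of $\Lambda$ acts on $\M$ through the total charge. Let $E$ be the average over this group and $\M_0$ its range. Then $\M_0$ is generated by the $U$ with charges $-q,q$, and $\omega^T$ vanishes on all other $U$.

We compute the Weyl relations in $\M_0$. Passing to the opposite algebra changes the sign of all three terms of \eqref{Sigma}. The map $u\mapsto-e^u$ reverses orientation, which restores the sign of the first two. So the third terms for $A$ and $B$ cancel. We also replace $\rho_R(u)$ by $\rho_R(L-u)$ on both intervals, which changes the sign of the second term. The form governing the $U$ is now the sum of $\sigma$ over the four real components of $\rho^A,\rho^B$.

This sum is invariant under orthogonal transformations of the components. Put
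\begin{equation}\label{pm}
\rho^\pm=(\rho^\pm_1,\rho^\pm_2)=\frac1{\sqrt2}\,O(\rho^B\pm\rho^A),
\end{equation}
where $O=1$ for the boson and $O=O_0:=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ for the Dirac field. In both cases $\rho^+$ has charge $0$ and $\rho^-$ has charge $(\nu_1,\nu_2)=(m+n,m-n)$. The functions $\rho^\pm$ are otherwise arbitrary.

Put $U'=U$ for the boson and $U'=(-1)^mU$ for the Dirac field. The map
\begin{equation}\label{iso}
U'\mapsto w(\rho_1^+)\otimes w(\rho_2^+)\otimes w(\rho_1^-)\otimes w(\rho_2^-)
\end{equation}
preserves the Weyl relations.

For functions of total charge zero, a term of the form $k(u)+k(v)$ in the kernel of \eqref{vac} does not contribute. So that kernel may be replaced by $\ln|\sinh\frac{u-v}2|$ within each interval, and by $\ln\cosh\frac{u-v}2$ between the intervals. Both are invariant under the reflection of $J$. It follows that \eqref{iso} carries $\omega\otimes\omega$ to $\omega_i^{\otimes4}$. These states are faithful, so by uniqueness of the GNS representation \eqref{iso} extends to an isomorphism
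$$\M_0\simeq\U\bar\otimes\,\U\bar\otimes(\F\bar\otimes\F)^{\ev}.$$

By Definition \ref{defneg} and \eqref{phase},
$$\omega^T(U')=(-1)^{mn}\,\omega(W(\rho^A+\rho^B)).$$
For the boson this is immediate. For the Dirac field, the phase in $\omega^T(U)$ is $i^{m^2-n^2}$, multiplied by $i$ when $m+n$ is odd. It equals $-1$ if $m$ is odd and $n$ is even, and $1$ otherwise. So it is $(-1)^{m+mn}$, as required.

In the variables \eqref{pm}, the quadratic form in $\omega(W(\rho^A+\rho^B))$ has the sum of the two kernels above for $\rho^+$, and their difference for $\rho^-$. The sum is $\ln|\sinh(u-v)|$ up to a constant, and the difference is $\ln\tanh\frac{|u-v|}2$. Moreover
$$(-1)^{mn}=e^{i\pi\nu_1^2/4}\,e^{-i\pi\nu_2^2/4}.$$
By \eqref{tanh}, $\omega^T$ therefore agrees on all $U$ with the normal functional
$$(\omega_{2i}\otimes\omega_{2i}\otimes\varphi_i\otimes\varphi_{-i})\circ E.$$
Both functionals are normal in each tensor factor separately, so they agree on the algebraic tensor product. Since $\omega_{2i}$ is a state, the assertion about norms follows.

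For $SU(2)_1$ the second components are absent, and $\nu_1=2m$.
\end{proof}

\begin{lemma}\label{glue}
The restriction of $\varphi_i\otimes\varphi_{-i}$ to $(\F\bar\otimes\F)^{\ev}$ has the same norm as the quasi-free functional with the selfadjoint covariance
\begin{equation}\label{C}
C=\begin{pmatrix}R_i&-i\Pi\\ i\Pi&R_i\end{pmatrix}\oplus C_{2i}\oplus C_{2i}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi_j$ and $\psi_j'$ generate the graded tensor product of two copies of $\F$, and order the fields as $\psi_1,\psi_1',\psi_2,\psi_2'$. Send $a\otimes b$ to $ab'$ if $a,b$ are even, and to $iab'$ if they are odd. This is a $*$-homomorphism which preserves the product vacuum. So it identifies $(\F\bar\otimes\F)^{\ev}$ with the even part of the graded product.

The kernels $R_\kappa$ and $C_{2\kappa}$ are even in $\kappa$, and \eqref{two} gives
$$\varphi_i(\psi_1(u))\,\varphi_{-i}(\psi_1(v))=\frac1{2\pi}=\phi_C(i\psi_1(u)\psi_1'(v)).$$
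Let $a,b$ be monomials. The contraction between the two copies has rank one, so in Wick's rule for $\phi_C(ab')$ the terms with two or more such contractions cancel. For even $a,b$ this leaves $\varphi_i(a)\varphi_{-i}(b)$. For odd $a,b$ it leaves the terms with exactly one contraction between the copies. Wick's rule in $\hat\F$ gives, for odd $r$,
$$\varphi_\kappa(\chi_1\cdots\chi_r)=\sum_j(-1)^{j-1}\varphi_\kappa(\chi_j)\,\varphi_\kappa(\chi_1\cdots\widehat{\chi_j}\cdots\chi_r),$$
where the $\chi_j$ are smeared fields. Hence those terms add up to $\phi_C(iab')=\varphi_i(a)\varphi_{-i}(b)$.

The two functionals thus agree on the even part. Since $\phi_C$ is even, its norm is that of its restriction to the even part.
\end{proof}

\subsection{Determinants of the singular integral operators}

For $C-Q$ trace class and $\lambda$ outside the spectrum of $Q$, let
$$\Delta_{C/Q}(\lambda)=\det\big((\lambda-C)(\lambda-Q)^{-1}\big).$$
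These determinants satisfy $\Delta_{C/Q}\Delta_{Q/Q'}=\Delta_{C/Q'}$. For selfadjoint $C$, the zeros of $\Delta_{C/Q}$ are the eigenvalues of $C$ outside the spectrum of $Q$, with multiplicity \cite[Ch.~IV]{GK}. We parametrize $\lambda>1$ by $s>0$:
\begin{equation}\label{s}
s=\frac1{2\pi}\ln\frac\lambda{\lambda-1},\qquad 2\lambda-1=\coth\pi s,\qquad |d\lambda|=\frac{\pi\,ds}{2\sinh^2\pi s}.
\end{equation}

\begin{lemma}\label{det}
Let $\kappa=i$, or let $\kappa=1$ and $L<\pi$. Put $N=C_{2\kappa}$ and $N_z=e^{izu}Ne^{-izu}$. Then for $z,\tau\in{\mathbb C}$ and $\lambda>1$:

(1) $\Delta_{N_z/N}(\lambda)=e^{-zLs}$;

(2) $\Delta_{(R_\kappa+\tau\kappa\Pi)/N}(\lambda)=\cosh\kappa Ls-\tau\sinh\kappa Ls$.
\end{lemma}

\begin{proof}
(1) This is a formula of Helton--Howe type \cite{HH}, and we give a direct proof. The kernel of $N_z-N$ is smooth and entire in $z$, and $\lambda-N_z$ is similar to $\lambda-N$. The operator $i[u,N]$ has a smooth kernel which equals $1/2\pi$ on the diagonal. By cyclicity of the trace and $\|N\|\le1$,
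$$\partial_z\ln\Delta_{N_z/N}=-\Tr\big(i[u,N](\lambda-N)^{-1}\big)=-\sum_{n\ge1}\frac{\Tr\,i[u,N^n]}{n\lambda^n}.$$
By \eqref{diag}, $N^n-N$ is convolution by a Schwartz function in the variable $y$. So the trace class operator $[u,N^n-N]$ has a continuous kernel which vanishes on the diagonal, and its trace is zero. Hence $\Tr\,i[u,N^n]=L/2\pi$ for all $n$, and the derivative is $-Ls$.

(2) Since $\Pi$ has rank one, the left side is affine in $\tau$. The identity $\cot z\pm i=e^{\pm iz}/\sin z$ shows that $R_\kappa\pm\kappa\Pi=N_{\pm\kappa}$. So (1) gives the values at $\tau=\pm1$.
\end{proof}

\subsection{The proof of Theorem \ref{main1}}

\begin{theorem}\label{main1}
Let $\ell=\ln\frac{1+\sqrt x}{1-\sqrt x}$. For the massless Dirac field and for the self-dual boson,
$$\E(A,B)=\sum_{j=0}^\infty\ln\coth\frac{(2j+1)\pi^2}{4\ell}=\frac12\ln\frac{\theta_3(e^{-2\ell})}{\theta_2(e^{-2\ell})}.$$
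For the chiral net $SU(2)_1$ the same formula holds with $\ell/2$ in place of $\ell$.
\end{theorem}

\begin{proof}
By Proposition \ref{fold} and Lemmas \ref{glue} and \ref{norm}, we need the eigenvalues larger than $1$ of the operator \eqref{C}. The summands $N=C_{2i}$ have none, by \eqref{diag}. A constant unitary matrix turns the first summand into $(R_i+\Pi)\oplus(R_i-\Pi)$. By Lemma \ref{det} with $\kappa=i$ and $\tau=\mp i$, its determinant relative to $N\oplus N$ is
$$(\cos\ell s-\sin\ell s)(\cos\ell s+\sin\ell s)=\cos2\ell s .$$
The zeros are simple and lie at $s_j=(2j+1)\pi/(4\ell)$, $j\ge0$. By \eqref{s} they contribute $\ln\coth\pi s_j$, which gives the series.

With $z=e^{-\pi^2/(2\ell)}$, the series equals
$$\ln\prod_{j\ge0}\frac{1+z^{2j+1}}{1-z^{2j+1}}=\frac12\ln\frac{\theta_3(z)}{\theta_4(z)}.$$
Jacobi's imaginary transformation gives the stated form.

For $SU(2)_1$ the covariance is $R_i\oplus C_{2i}$, and the determinant is $\cos\ell s$.
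\end{proof}

The leading terms of the two expressions in the theorem give the limiting behaviour.

\begin{corollary}
For the Dirac field and the self-dual boson, $\E(A,B)$ is strictly positive for every $x$, and
$$\E\sim2e^{-\pi^2/(4\sqrt x)}\quad(x\to0),\qquad\E=-\tfrac14\ln(1-x)+O(1-x)\quad(x\to1).$$
\end{corollary}

\section{Mutual information in the case of lattice nets}\label{mut}

\subsection{Relative entropy as an integral of determinants}

We return to the setting of \S\ref{qf} and write $S(C,Q)=S(\phi_C,\phi_Q)$. The next lemma follows the finite dimensional approximation of \cite{LX}. Monotonicity of classical relative entropy takes the place of Lieb's theorem there.

\begin{lemma}\label{entropy}
If $0\le C\le1$ and $C-Q$ is trace class, then
$$S(C,Q)=\int_1^\infty\Big(-\Tr\big((C-Q)(\lambda-Q)^{-1}\big)-\ln\Delta_{C/Q}(\lambda)\Big)d\lambda,$$
and the integrand is non-negative.
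\end{lemma}

\begin{proof}
Suppose first that $H$ has finite even dimension. The description of the densities in the proof of Lemma \ref{norm} gives
$$S(C,Q)=\Tr\,(1-C)\big(\ln(1-C)-\ln(1-Q)\big).$$
Since $\Tr\,C=\Tr\,Q$, the first term of the integrand integrates to $\Tr(C-Q)\ln(1-Q)$. The second integrates to $\Tr\big((1-C)\ln(1-C)-(1-Q)\ln(1-Q)\big)$. Their sum is $S(C,Q)$.

The integrand is the relative entropy of the centred complex Gaussian measures with covariances $\lambda-C$ and $\lambda-Q$. Compressing the covariances amounts to taking marginals. So the integrand is non-negative and decreases under compression.

In general, apply this to $p_nCp_n$ and $p_nQp_n$, with $p_n$ as in Lemma \ref{norm}. The integrands increase with $n$. They converge to the stated one, because $p_n(C-Q)p_n$ converges in trace norm and the resolvents converge strongly. Now use monotone convergence and Theorem \ref{OP}(1).
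\end{proof}

\subsection{Folding antipodal intervals}

Put $L=\alpha$ and $t=\tan(\theta/2)$. We take $A$ and $B$ to be given by $\theta=u-\frac{\pi+\alpha}2$ and $\theta=u+\frac{\pi-\alpha}2$, $u\in J$. Then $x=\sin^2(\alpha/2)$. From now on $Q=C_1$, $N=C_2$, $R=R_1$, and
$$\hat R=\begin{pmatrix}\frac12&-ie^*\\ ie&R\end{pmatrix}\quad{\rm on}\ \ {\mathbb C}\oplus L^2(J),$$
where $e$ is the constant function $(4\pi)^{-1/2}$. Thus $\hat R$ is the covariance of $\gamma/\sqrt2,\psi_1$ in \eqref{two} for $\kappa=1$.

\begin{proposition}\label{fold2}
The mutual informations of the chiral net $SU(2)_1$ and of the boson with $\eta=2$ are
$$I_{SU(2)_1}=3S(N,Q)+S(R,Q),\qquad I_{\eta=2}=6S(N,Q)+S(R,Q)+S(\hat R,\tfrac12\oplus Q).$$
\end{proposition}

\begin{proof}
We repeat the proof of Proposition \ref{fold} for $\M=\A(A)\bar\otimes\A(B)$. The fixed point algebra $\M_0$ is generated by $U'=(-1)^{mn}W(\rho^A)\otimes W(\rho^B)$ with charges $-q,q$. By locality and \eqref{phase}, these obey the same relations as the $W(\rho^A+\rho^B)$. For such functions the third term of \eqref{Sigma} is zero, and the two cross terms between $A$ and $B$ in $\sigma$ cancel. After reflecting the components $\rho_R$, the form is again the sum of $\sigma$ over four components.

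For $\eta=2$ use \eqref{pm} with $O=O_0$. The charge of $\rho^-$ is $(\sqrt{2\eta}\,m,\sqrt{2/\eta}\,n)=(2m,n)$. The kernel of \eqref{vac} becomes $\ln|\sin\frac{u-v}2|$ within each interval and $\ln\cos\frac{u-v}2$ between them. So \eqref{iso} extends to an isomorphism
$$\M_0\simeq\U\bar\otimes\,\U\bar\otimes\F^{\ev}\bar\otimes\F$$
which carries $\omega\otimes\omega$ to $\omega_1^{\otimes4}$. By \eqref{tan}, the state $a\otimes b\mapsto\omega(ab)$ is
$(\omega_2\otimes\omega_2\otimes\varphi_1\otimes\varphi_1)\circ E$.
In particular it is normal.

We now apply parts (2) and (3) of Theorem \ref{OP}, viewing the four factors as fixed point algebras in $\F,\F,\F$ and $\hat\F$. By Lemma \ref{entropy}, $S(C,Q)$ is additive under direct sums. So each factor $\U$ contributes $2S(N,Q)$. The third factor contributes $S(R,Q)+S(N,Q)$, and the fourth contributes $S(\hat R,\frac12\oplus Q)+S(N,Q)$.

For $SU(2)_1$ take $O=1$. Then $\M_0\simeq\U\bar\otimes\F^{\ev}$, and the two states are $\omega_2\otimes\varphi_1$ and $\omega_1\otimes\omega_1$.
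\end{proof}

\subsection{The proof of Theorem \ref{main2}}

We need two integrals. The first comes from the theorem of \cite{LX} that, for one complex chiral fermion, the relative entropy of the vacuum on $A\cup B$ with respect to the graded product of its restrictions is $-\frac16\ln(1-x)$.

\begin{lemma}\label{int1}
The function $-\ln\Delta_{N/Q}$ is non-negative on $(1,\infty)$, and
$$-4\int_1^\infty\ln\Delta_{N/Q}\,d\lambda=-\tfrac16\ln(1-x).$$
\end{lemma}

\begin{proof}
Each of the two real components of the fermion has, on $A\cup B$, the covariance
$$\begin{pmatrix}Q&iY\\-iY&Q\end{pmatrix},\qquad Y(u,v)=\frac1{4\pi\cos\frac12(u-v)}.$$
The product state has covariance $Q\oplus Q$. The difference is off-diagonal, so the trace term in Lemma \ref{entropy} vanishes. A constant unitary matrix turns the first covariance into
$$(Q+Y)\oplus(Q-Y)=N_{1/2}\oplus N_{-1/2}.$$
By Lemma \ref{det}(1), its determinant relative to $Q\oplus Q$ is $\Delta_{N/Q}^2$. Now apply Lemma \ref{entropy} and the theorem just quoted.
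\end{proof}

\begin{lemma}\label{int2}
Let $D=3N+R-4Q$. Then $\int_1^\infty\Tr\big(D(\lambda-Q)^{-1}\big)d\lambda=0$, as an improper integral.
\end{lemma}

\begin{proof}
Since $D^t=-D$ and $Q^t=1-Q$, the integrand is $\frac12\Tr(f_\lambda(Q)D)$, where
$$f_\lambda(r)=\frac1{\lambda-r}-\frac1{\lambda-1+r}.$$
For fixed $r\in(0,1)$ this has constant sign in $\lambda$, and its integral is $\ln\frac r{1-r}$. Put $k=\ln Q-\ln(1-Q)$. The integrals of $f_\lambda(Q)$ over compact intervals exhausting $(1,\infty)$ then have the form $h(Q)k$, with $0\le h\le1$ and $h(Q)\to1$ strongly. So it suffices to show that $kD$ is trace class with trace zero.

By \eqref{diag}, $k=2\pi i\,d/dy$. In the variable $u$ this is $2\pi i(\beta\partial_u+\frac12\beta')$, where $\beta=du/dy$ is smooth on $\bar J$. Smooth functions on $\bar J$ become, as half-densities, Schwartz functions of $y$, so they lie in the domain of $k$. The kernel of $D$ is smooth on $\bar J\times\bar J$. It is $O((u-v)^3)$, because
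$$\frac3{\sin z}+\cot z-\frac2{\sin(z/2)}=O(z^3).$$
Hence $kD$ has a smooth kernel which vanishes on the diagonal.
\end{proof}

\begin{theorem}\label{main2}
Let $x=\sin^2(\alpha/2)$, $0<\alpha<\pi$, and let $g$ be given by \eqref{g}.

(1) For the chiral net $SU(2)_1$,
$$I(A,B)=-\tfrac16\ln(1-x)-g(\alpha).$$

(2) For the compactified boson with $\eta=2$,
$$I(A,B)=-\tfrac13\ln(1-x)+\tfrac12\ln2-g(\alpha)-g(\pi-\alpha).$$
\end{theorem}

\begin{proof}
(1) By Proposition \ref{fold2} and Lemma \ref{entropy},
$$I_{SU(2)_1}=\int_1^\infty\Big(-\Tr\big(D(\lambda-Q)^{-1}\big)-4\ln\Delta_{N/Q}-\ln\Delta_{R/N}\Big)d\lambda .$$
Lemma \ref{det} gives $\Delta_{R/N}=\cosh\alpha s$, and by \eqref{s} the integral of its logarithm is $g(\alpha)$. The other two terms are given by Lemmas \ref{int2} and \ref{int1}.

(2) We have $\Pi=2ee^*$. Lemma \ref{det}(2) therefore gives
$$1-2\tau\langle e,(\lambda-R)^{-1}e\rangle=\Delta_{(R+\tau\Pi)/R}=1-\tau\tanh\alpha s .$$
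By Schur's formula and \eqref{s},
$$\Delta_{\hat R/(\frac12\oplus R)}=1-\frac{\langle e,(\lambda-R)^{-1}e\rangle}{\lambda-\frac12}
=1-\tanh\alpha s\,\tanh\pi s=\frac{\cosh(\pi-\alpha)s}{\cosh\alpha s\,\cosh\pi s}.$$
The off-diagonal entries of $\hat R$ do not contribute to the trace term in Lemma \ref{entropy}. Hence
$$S(\hat R,\tfrac12\oplus Q)=S(R,Q)+g(\alpha)+g(\pi)-g(\pi-\alpha).$$
By Proposition \ref{fold2}, it follows that $I_{\eta=2}=2I_{SU(2)_1}+g(\alpha)+g(\pi)-g(\pi-\alpha)$. Finally, integration by parts gives
\begin{equation}\label{g2}
g(\alpha)=\alpha\int_0^\infty\frac{\tanh\alpha s}{e^{2\pi s}-1}\,ds,\qquad
g(\pi)=\pi\int_0^\infty\frac{ds}{e^{2\pi s}+1}=\frac12\ln2 .
\end{equation}
\end{proof}

\subsection{Limits and special values}

As $x\to1$, the mutual information of $SU(2)_1$ is $-\frac16\ln(1-x)-\frac12\ln2+o(1)$. This net has global index $\mu=2$, so the constant is the term $-\frac12\ln\mu$ of \cite{LX}. Theorem \ref{main2} gives the violation of duality discussed there at every cross ratio:
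$$I(x)-I(1-x)-\frac16\ln\frac x{1-x}=g(\pi-\alpha)-g(\alpha).$$

From \eqref{g} and \eqref{g2} we find $g(\alpha)=\frac{\alpha^2}{24}-\frac{\alpha^4}{720}+O(\alpha^6)$ and $g'(\pi)=\frac\pi{16}$. Thus, as $x\to0$,
$$I_{SU(2)_1}\sim\frac{x^2}{20},\qquad I_{\eta=2}\sim\frac\pi8\sqrt x .$$
The replica prediction of \cite{CCT2} is that each lowest field of dimension $d$ contributes
$$\frac{\sqrt\pi\,\Gamma(2d+1)}{4^{2d+1}\,\Gamma(2d+\frac32)}\,x^{2d}.$$
It agrees with both limits: $SU(2)_1$ has three currents with $d=1$, and the boson with $\eta=2$ has two fields with $d=\frac14$.

At the symmetric point, the substitution $z=e^{-\pi s}$ in \eqref{g2} gives $g(\pi/2)=\frac12\ln2-\frac14$. So at the radius of the XX chain, two intervals with $x=\frac12$ have mutual information
$$I=\frac12-\frac16\ln2 .$$

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Ar} H. Araki, On quasifree states of CAR and Bogoliubov automorphisms, Publ. RIMS 6 (1970/71), 385--442.

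\bibitem{AHRT} M. Arias, M. Huerta, A. Rotaru, E. Tonni, Entanglement negativity for a free scalar chiral current, preprint (2026).

\bibitem{ACHP} R. Arias, H. Casini, M. Huerta, D. Pontello, Entropy and modular Hamiltonian for a free chiral scalar in two intervals, Phys. Rev. D 98 (2018), 125008.

\bibitem{BDT} V. Benedetti, I. Davila-Cuba, E. Tonni, Jones index from R\'enyi entropies in the Ising conformal field theory, arXiv:2603.13013.

\bibitem{CCT1} P. Calabrese, J. Cardy, E. Tonni, Entanglement entropy of two disjoint intervals in conformal field theory, J. Stat. Mech. (2009), P11001.

\bibitem{CCT2} P. Calabrese, J. Cardy, E. Tonni, Entanglement entropy of two disjoint intervals in conformal field theory II, J. Stat. Mech. (2011), P01021.

\bibitem{CCT3} P. Calabrese, J. Cardy, E. Tonni, Entanglement negativity in quantum field theory, Phys. Rev. Lett. 109 (2012), 130502; Entanglement negativity in extended systems: a field theoretical approach, J. Stat. Mech. (2013), P02008.

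\bibitem{CR} A. L. Carey, S. N. M. Ruijsenaars, On fermion gauge groups, current algebras and Kac--Moody algebras, Acta Appl. Math. 10 (1987), 1--86.

\bibitem{CH} H. Casini, M. Huerta, Reduced density matrix and internal dynamics for multicomponent regions, Class. Quantum Grav. 26 (2009), 185005.

\bibitem{CTC} A. Coser, E. Tonni, P. Calabrese, Towards the entanglement negativity of two disjoint intervals for a one dimensional free fermion, J. Stat. Mech. (2016), 033116.

\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara, T. Miwa, Transformation groups for soliton equations IV, Physica D 4 (1982), 343--365.

\bibitem{DCT} C. De Nobili, A. Coser, E. Tonni, Entanglement entropy and negativity of disjoint intervals in CFT: some numerical extrapolations, J. Stat. Mech. (2015), P06021.

\bibitem{EZ} V. Eisler, Z. Zimbor\'as, On the partial transpose of fermionic Gaussian states, New J. Phys. 17 (2015), 053048.

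\bibitem{FPS} S. Furukawa, V. Pasquier, J. Shiraishi, Mutual information and boson radius in a $c=1$ critical system in one dimension, Phys. Rev. Lett. 102 (2009), 170602.

\bibitem{GK} I. C. Gohberg, M. G. Krein, Introduction to the theory of linear nonselfadjoint operators, AMS, 1969.

\bibitem{HLR} M. Headrick, A. Lawrence, M. Roberts, Bose--Fermi duality and entanglement entropies, J. Stat. Mech. (2013), P02022.

\bibitem{HH} J. W. Helton, R. Howe, Integral operators: commutators, traces, index and homology, Lecture Notes in Math. 345 (1973), 141--209.

\bibitem{HN} C. P. Herzog, T. Nishioka, Entanglement entropy of a massive fermion on a torus, JHEP 03 (2013), 077.

\bibitem{HW} C. P. Herzog, Y. Wang, Estimation for entanglement negativity of free fermions, J. Stat. Mech. (2016), 073102.

\bibitem{Jing} N. Jing, Vertex operators, symmetric functions, and the spin group $\Gamma_n$, J. Algebra 138 (1991), 340--398.

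\bibitem{KVW} I. Klich, D. Vaman, G. Wong, Entanglement Hamiltonians for chiral fermions with zero modes, Phys. Rev. Lett. 119 (2017), 120401.

\bibitem{LMR} R. Longo, P. Martinetti, K.-H. Rehren, Geometric modular action for disjoint intervals and boundary conformal field theory, Rev. Math. Phys. 22 (2010), 331--354.

\bibitem{LX} R. Longo, F. Xu, Relative entropy in CFT, Adv. Math. 337 (2018), 139--170.

\bibitem{MRPR} S. Marcovitch, A. Retzker, M. B. Plenio, B. Reznik, Critical and noncritical long-range entanglement in Klein--Gordon fields, Phys. Rev. A 80 (2009), 012325.

\bibitem{OP} M. Ohya, D. Petz, Quantum entropy and its use, Springer, 1993.

\bibitem{PS} A. Pressley, G. Segal, Loop groups, Oxford University Press, 1986.

\bibitem{RT} K.-H. Rehren, G. Tedesco, Multilocal fermionization, Lett. Math. Phys. 103 (2013), 19--36.

\bibitem{SSR} H. Shapourian, K. Shiozaki, S. Ryu, Partial time-reversal transformation and entanglement negativity in fermionic systems, Phys. Rev. B 95 (2017), 165101.

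\bibitem{VW} G. Vidal, R. F. Werner, Computable measure of entanglement, Phys. Rev. A 65 (2002), 032314.

\bibitem{WMB} H. Wichterich, J. Molina-Vilaplana, S. Bose, Scaling of entanglement between separated blocks in spin chains at criticality, Phys. Rev. A 80 (2009), 010304.

\bibitem{Xu} F. Xu, Mutual information and the global index for conformal nets, arXiv:2612.01718.

\end{thebibliography}}

\end{document}
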